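# Non-uniqueness of Ricci flow through singularities on closed four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit metric on $S^1\times S^3/Q_8$ whose Ricci flow forms a Type I neckpinch and then has two smooth continuations, one on $S^4$ and one on an $S^2$-bundle over $\mathbb{RP}^2$. Both have positive scalar curvature and are uniformly noncollapsed. No smooth continuation retains all the symmetries of the initial metric. We also prove non-uniqueness through a neck $\mathbb R\times S^3/\mathbb Z_k$ for every $k\ge3$, confirming Haslhofer's prediction that quotient necks cause non-uniqueness. It follows that Ricci flow through singularities is non-unique on closed manifolds in every dimension $n\ge4$.

## 1. Introduction

### 1.1 Previous results

In dimension three, Ricci flow through singularities exists by Kleiner–Lott [KL] and is unique by Bamler–Kleiner [BK]. Haslhofer [H1] extended uniqueness to higher-dimensional flows satisfying a canonical neighbourhood assumption.

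The strongest previous non-uniqueness result is due to Angenent–Knopf [AK2]. They constructed **noncompact** shrinking solitons in dimensions **$n\ge5$** with several continuations. This left two problems.

1. *Does non-uniqueness occur on closed manifolds?* Stolarski [St] raised this question. He took a first step by realizing the Angenent–Knopf shrinkers as singularity models of closed flows.
2. *Does it occur in dimension four?* This is left open in [AK2] and discussed by Bamler–Chen [BC]. Haslhofer [H2, Conjecture 1.9] conjectured that quotient necks cause non-uniqueness. He proposed resolving them with Appleton's steady solitons [A1], as an alternative to the rotationally symmetric caps of Angenent–Caputo–Knopf [ACK].

In dimension four, non-uniqueness is known for *singular initial data*. Examples are the flat cones $\mathbb C^2/\mathbb Z_k$, $k\geq 3$ [FIK], and the cones of unstable expanders (Deruelle–Ozuch–Schulze [DOS]). These examples do not start from a smooth flow. Compact flows out of, or through, conical singularities are constructed or described in [GS, CHL, KO].

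We answer both questions affirmatively.

### 1.2 New results

Let $g(t)$, $t\in[0,T)$, be a Ricci flow on a closed manifold $M$ that becomes singular at $T$. Let $\Omega\subset M$ be the open set of points near which the curvature stays bounded. Let $g(T)$ be the smooth limit metric on $\Omega$.

A **smooth continuation** is a Ricci flow $g_+(t)$, $t\in(T,T+\tau]$, on a closed manifold $M_+$, together with an open embedding $\iota:\Omega\to M_+$, such that as $t\downarrow T$:

- **(C1)** $\iota^*g_+(t)\to g(T)$ in $C^\infty_{\rm loc}(\Omega)$.
- **(C2)** $d_{g_+(t)}(\iota x,\iota y)\to d_{g(T)}(x,y)$ locally uniformly. Moreover, for each $\varepsilon>0$ there is a compact $K\subset\Omega$ such that $\iota(K)$ is $\varepsilon$-dense for all $t$ near $T$.

In particular, the slices converge in the Gromov–Hausdorff sense to the completion of $(\Omega,g(T))$. The union
$$\mathcal M=(M\times[0,T))\cup(\Omega\times\{T\})\cup(M_+\times(T,T+\tau])$$
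is a Ricci flow spacetime in the sense of [KL, AK2]. Two continuations are **equivalent** if some diffeomorphism is an isometry between them on their common time interval and intertwines the embeddings.

We call a continuation **admissible** if it also has the following properties.

- **(A1)** The scalar curvature $R$ is positive and proper on $\mathcal M$. Its spatial minimum is continuous and nondecreasing in $t$.
- **(A2)** The total volume is continuous in $t$.
- **(A3)** The slices $t\ne T$ are $\kappa$-noncollapsed at scales $\le1$, with $\kappa>0$ independent of $t$.
- **(A4)** $|\mathrm{Rm}|\le C_\sigma|t-T|^{-\sigma}$ for every $\sigma>1$.

Regard $S^3$ as the unit quaternions. The subgroups $\mathbb Z_k=\langle e^{2\pi\mathbf i/k}\rangle$ and $Q_8=\{\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k\}$ act on the right. For $\Sigma=S^3/\Gamma$, with its metric $g_\Sigma$ of curvature one, put
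$$g_0=\Lambda^2dx^2+(2-\cos x)^2g_\Sigma\qquad\text{on }(\mathbb R/2\pi\mathbb Z)\times\Sigma. \tag{1.1}$$
For the values of $\Lambda$ below, the flow of $g_0$ has a Type I singularity exactly along $\{x=0\}$ (Proposition 3.1).

**Theorem A.** *Let $\Gamma=Q_8$ and $\Lambda=100$.*

1. *The flow of $g_0$ has an admissible smooth continuation on $S^4$. It has another on an $S^2$-bundle over $\mathbb{RP}^2$.*
2. *For every smooth continuation $(M_+,g_+,\iota)$ there is an isometry $\Phi$ of $g_0$ such that $(M_+,g_+,\iota\circ\Phi)$ is not equivalent to it.*

By part 2, no isometry-invariant condition can single out a unique smooth continuation.

**Theorem B.** *Let $\Gamma=\mathbb Z_k$ with $k\ge3$, and let $\Lambda=25k$. The flow of $g_0$ has an admissible smooth continuation on an $S^2$-bundle over $S^2$. It also has a continuation as an orbifold Ricci flow on $S^4/\mathbb Z_k$ satisfying (C1), (C2) and (A1)–(A4).*

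**Corollary C.** *For all $n\ge4$ and $m\ge1$, there is a Ricci flow on a closed connected $n$-manifold with admissible smooth continuations on $m+1$ pairwise non-homeomorphic manifolds.*

We do not impose the canonical neighbourhood assumption of [H1], so there is no conflict with that paper. We treat the explicit necks (1.1), rather than arbitrary quotient necks. We do not identify the blow-ups of our caps with Appleton's solitons, and the proofs do not require this.

### 1.3 Method

We adapt the strategy of Ghosh [Gh] for Lagrangian mean curvature flow. One glues a local model into the singularity to obtain an approximate flow whose error vanishes to infinite order at the singular time. One then corrects it in weighted norms, starting from the singular time itself. Different models give different flows.

In [Gh] the models are expanders. Ours are not self-similar, and we only bound their curvature by $t^{-\sigma}$ with $\sigma>1$. We therefore replace polynomial weights by $e^{-c/t}$, which works whenever $\sigma<2$ (Section 2). Section 3 analyses the neckpinch, and Section 4 constructs the models. Theorem A arises because $Q_8$ contains three copies of $\mathbb Z_4$, so each side of the neck can be capped in three ways.

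### 1.4 Standard tools

We use Shi's existence theorem and derivative estimates for complete flows of bounded curvature [Sh], including the standard local estimates up to $t=0$. We use the uniqueness of such flows [CZ], which implies that isometries are preserved. We also use Hamilton's compactness theorem [Ha] and the following two results.

- **(P1)** [P, 10.3], [Lu]. There is $\varepsilon_n>0$ with the following property. Suppose a complete bounded-curvature flow has, at time $0$, $|\mathrm{Rm}|\le r^{-2}$ on $B(y,r)$ and $\operatorname{vol}B(y,r)$ at least $1-\varepsilon_n$ times the Euclidean value. Then $|\mathrm{Rm}|(y,t)\le(\varepsilon_nr)^{-2}$ for $t\le(\varepsilon_nr)^2$.
- **(P2)** [P, 11.4]. A complete nonflat ancient flow with bounded nonnegative curvature operator, $\kappa$-noncollapsed at all scales, has asymptotic volume ratio zero.

## 2. Gluing at the singular time

Call a family of tensors $h(t)$, $t\in(0,\tau]$, **negligible** if for each $j$ there is $c_j>0$ with $\|h(t)\|_{C^j}=O(e^{-c_j/t})$.

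**Theorem 2.1.** *Let $\bar g(t)$, $t\in(0,\tau]$, be a smooth family of metrics on a closed manifold, and let $1<\sigma<2$. Suppose that, in the norms of $\bar g(t)$,*
$$|\nabla^j\mathrm{Rm}(\bar g)|\le C_jt^{-\sigma(1+j/2)}\ \text{ for all }j,\qquad E:=\partial_t\bar g+2\mathrm{Ric}(\bar g)\ \text{ is negligible}.$$
*Then there is a Ricci flow $g(t)$ on some interval $(0,\tau']$ such that $g-\bar g$ is negligible. Every diffeomorphism preserving all the $\bar g(t)$ preserves $g(t)$.*

*Proof.* Assume $\tau\le1$ and put $\lambda=t^{\sigma/2}$.

**Step 1: comparison of norms.** We have $|\nabla^j\partial_t\bar g|\le C_j\lambda^{-2-j}$. Integrating the case $j=0$ shows that $\bar g(t)$ and $\bar g(\tau)$ agree up to a factor $\exp(Ct^{1-\sigma})$. Next integrate $\partial_t\bar\Gamma=\bar g^{-1}*\nabla\partial_t\bar g$ and, inductively, its $\bar g(\tau)$-derivatives. This shows that the $C^j$ norms of $\bar g(t)$ and $\bar g(\tau)$ agree up to a factor
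$$\exp(C_jt^{1-\sigma})=e^{o(1/t)}.$$
So negligibility means the same for $\bar g(t)$ as for a fixed metric.

**Step 2: the weighted estimate.** For $t_0>0$, solve the Ricci–DeTurck equation
$$\partial_t\tilde g=-2\mathrm{Ric}(\tilde g)+\mathcal L_W\tilde g,\qquad W^c=\tilde g^{ab}(\tilde\Gamma^c_{ab}-\bar\Gamma^c_{ab}),\qquad\tilde g(t_0)=\bar g(t_0).$$
By the standard formula [Sh], $h=\tilde g-\bar g$ satisfies
$$\partial_th=\tilde g^{ab}\nabla_a\nabla_bh+\mathrm{Rm}(\bar g)*\Psi(h)+\tilde g^{-1}*\tilde g^{-1}*\nabla h*\nabla h-E,$$
where $\Psi$ is smooth and $\Psi(0)=0$.

Fix $m\ge3$. Put $h_j=\lambda^j|\nabla^jh|$ and $F=\sum_{j\le m}h_j^2$. As long as $F\le1/4$, differentiating $j\le m$ times gives
$$\lambda^{j+2}\big|(\partial_t-\tilde g^{ab}\nabla_a\nabla_b)\nabla^jh\big|\le C_m(F^{1/2}+h_{m+1})+\lambda^{j+2}|\nabla^jE|.$$
Indeed, every term other than $\nabla^jE$ contains a factor $\nabla^ih$. All such factors have $i\le m+1$, and at most one has $i=m+1$. Hence, for small $t$ and some $c_m>0$,
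$$\begin{aligned}(\partial_t-\tilde g^{ab}\nabla_a\nabla_b)F&\le\lambda^{-2}\big[-h_{m+1}^2+C_mF^{1/2}h_{m+1}+C_mF\big]+e^{-c_m/t}\\&\le C_m't^{-\sigma}F+e^{-c_m/t}.\end{aligned}$$

Since $\sigma<2$, there is $\tau_m>0$, independent of $t_0$, such that $c_mt^{-2}>C_m't^{-\sigma}+1$ and $e^{-c_m/t}<1/4$ on $(0,\tau_m]$. The maximum principle gives
$$F\le e^{-c_m/t}\qquad\text{for }t_0\le t\le\tau_m .$$
The case $m=3$ and parabolic regularity show that $\tilde g$ exists up to $\tau_3$, with locally uniform bounds on all derivatives. Letting $t_0\to0$ along a subsequence gives a solution on $(0,\tau_3]$ with $h$ negligible.

**Step 3: removing the gauge.** The field $W$ is negligible, so by Step 1 it extends by zero to $t=0$ together with all its spatial derivatives. Let $\Phi_t$ be the flow of $-W$ with $\Phi_0=\mathrm{id}$. Then $g=\Phi_t^*\tilde g$ is a Ricci flow, and
$$g(t)-\bar g(t)=\Phi_t^*h(t)-\int_0^t\Phi_{t'}^*\mathcal L_{W(t')}\bar g(t)\,dt'.$$
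This is negligible by Step 1. Each step preserves the symmetries of $\bar g$. ∎

The next lemma supplies negligible errors. Its proof is a weighted form of Kotschwar's energy argument [K1].

**Lemma 2.2.** *Let $g,\tilde g$ be smooth, possibly incomplete, Ricci flows on $U\times[0,\tau]$ with $g(0)=\tilde g(0)$. Then $g-\tilde g$ is negligible on every compact $K\subset U$.*

*Proof.* Put $X=\mathrm{Rm}-\widetilde{\mathrm{Rm}}$ and $Y=(g-\tilde g,\Gamma-\tilde\Gamma)$. Subtracting the evolution equations gives, on compact subsets,
$$|\partial_tY|\le C(|X|+|\nabla X|+|Y|),\qquad|\partial_tX-\Delta X-\operatorname{div}S|\le C(|X|+|Y|),$$
for a tensor $S$ with $|S|\le C|Y|$.

Choose compactly supported cutoffs $\eta,\chi$ with $\eta=1$ near $K$ and $\chi=1$ near $\operatorname{supp}\eta$. For $\mu\ge1$ let
$$I(t)=\int\chi^2e^{2\mu\eta}(|X|^2+|Y|^2)\,dV_{g(t)}.$$
Integrating by parts and absorbing the terms containing $\nabla X$ gives $I'\le C\mu^2I+C$. The last constant is independent of $\mu$, because $\eta=0$ wherever $\nabla\chi\ne0$. Since $I(0)=0$,
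$$\int_{\{\eta=1\}}|Y|^2\le Ce^{C\mu^2t-2\mu}.$$
Take $\mu=1/(Ct)$. Interpolating with the uniform bounds on all derivatives of $g-\tilde g$ proves the lemma. ∎

## 3. The neckpinch

**Proposition 3.1.** *Let $k\ge3$ and $\Lambda=25k$. The flow of (1.1) has the form $ds^2+\psi^2g_\Sigma$. It becomes singular at a time $T\le1/3$, and*
$$|\mathrm{Rm}|\le\frac C{T-t},\qquad R\ge\frac5{\psi^2},\qquad\Omega=(0,2\pi)\times\Sigma.$$
*On $\{0<x\le\pi/2\}$ we have $g(T)=dr^2+f(r)^2g_\Sigma$ with $r\in(0,r_1]$, where*
$$f(0^+)=0,\quad0<f'<\frac1{10k},\quad ff''<\frac12,\quad f'\ge c_\gamma f^{2\gamma}\ \text{ for every }\gamma\in(0,\tfrac12), \tag{3.1}$$
*with $c_\gamma>0$.*

*Proof.* The flow lifts to $S^1\times S^3$, where it is invariant under $O(4)$ and under $x\mapsto-x$. So it has the stated form, with $s$ the signed distance from $\{x=0\}$. Time derivatives are taken at fixed $x$. The equations are
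$$\psi_t=\psi_{ss}-\frac{2(1-\psi_s^2)}\psi,\qquad[\partial_t,\partial_s]=-3\frac{\psi_{ss}}\psi\partial_s.$$

**Step 1: basic bounds.** Put
$$u=\psi^2,\quad w=\psi_s,\quad\nu=\psi\psi_{ss},\quad z=u_{ss}=2\nu+2w^2,\quad\mathfrak a=\nu+1-w^2.$$
The quantity $\mathfrak a$ is from [AK1]. The sectional curvatures are $-\nu/u$ and $(1-w^2)/u$, so $uR=6-3z$. Differentiation gives
$$u_t=u_{ss}+2w^2-4,\qquad w_t=w_{ss}+\frac w\psi w_s+\frac{2w(1-w^2)}u,$$
$$z_t=z_{ss}-\frac w\psi z_s-\frac{8\nu^2}u,\qquad\mathfrak a_t=\mathfrak a_{ss}-\frac w\psi\mathfrak a_s-\frac{8w^2}u\mathfrak a.$$
Initially $z\le z_0:=3/\Lambda^2$ and $\mathfrak a\ge0$, and both bounds persist. The strong maximum principle and Hopf's lemma give $w>0$ for $0<x<\pi$ and $w_s(0,t)>0$.

Integrating $(u_s^2)_s\le2z_0u_s$ from $x=0$ gives $w^2\le z_0/2$. Therefore
$$|w|<\frac1{10k},\qquad-1\le\nu\le \frac{z_0}2,\qquad-6\le u_t\le-3,\qquad uR\ge5,\qquad|\mathrm{Rm}|\le\frac Cu.$$
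Let $u_0(t)=u(0,t)=\min u(\cdot,t)$. Since $u_0(0)=1$, we get $T\le1/3$, $u_0\to0$ and $u_0\ge3(T-t)$. This proves the Type I bound.

We also have $u\le9$ and $u(\pi/2,t)\ge2$. So the flow extends smoothly to time $T$ near $x=\pi/2$. By the strong maximum principle, $w(\pi/2,t)$ has a positive lower bound on $[0,T]$.

**Step 2: a lower bound for the slope.** This step is in the spirit of Friedman–McLeod [FM]. On $|x|\le\pi/2$ put
$$\zeta=\operatorname{sgn}(x)\sqrt{u-u_0},\qquad G=\zeta_s,\qquad G_0=G(0,t).$$
For $t<T$ these are smooth, because the minimum of $u$ is nondegenerate. The function $G$ is even and positive, and $\zeta G=\psi w$. From $u_0'=2G_0^2-4$ we obtain
$$\zeta_t=G_s+\frac{G^2-G_0^2}\zeta+\frac{\zeta G^2}u.$$
Differentiate, using $\nu=G^2+\zeta G_s-\zeta^2G^2/u$ in the commutator:
$$G_t-G_{ss}=\Big(\frac2\zeta-\frac\zeta u\Big)GG_s-\frac{G(G^2-G_0^2)}{\zeta^2}-\frac{2G^3}u+\frac{\zeta^2G^3}{u^2}. \tag{3.2}$$

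Fix $\gamma\in(0,1/2)$. Choose $\eta>0$ such that $9\eta^2<\gamma$, and such that $G>\eta u^\gamma$ at $t=0$ and along $x=\pi/2$. We claim that this inequality holds throughout $[0,\pi/2]\times[0,T)$. At a first point of equality,
$$G_t-G_{ss}\le\eta(\partial_t-\partial_s^2)u^\gamma\le\frac{\gamma G}u(6w^2-4)\le-\frac{3\gamma G}u. \tag{3.3}$$

Suppose this point has $x>0$. Then $G_s=\eta(u^\gamma)_s\ge0$, so the first term on the right of (3.2) is nonnegative. Also $G_0\ge\eta u_0^\gamma$, so
$$G^2-G_0^2\le G^2\big(1-(u_0/u)^{2\gamma}\big)\le G^2\zeta^2/u.$$
Suppose instead that $x=0$. Then the right side of (3.2) equals $G_{ss}-2G^3/u$, and $G_{ss}\ge\eta(u^\gamma)_{ss}\ge0$.

In both cases $G_t-G_{ss}\ge-3G^3/u$. With (3.3) this gives $\gamma\le G^2\le9\eta^2$, a contradiction. The claim follows.

**Step 3: the final metric.** The claim gives $\zeta_s\ge\eta\zeta^{2\gamma}$, hence
$$s\le C\psi^{1-2\gamma}\qquad(0\le x\le\pi/2). \tag{3.4}$$
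On the other hand,
$$s_t=3\int_0^s\frac{\psi_{ss}}\psi=\frac{3w}\psi+3\int_0^s\frac{w^2}u\ge0 .$$
So $\psi(x,T)>0$ for $x\ne0$, which identifies $\Omega$. Since $u$ converges uniformly as $t\uparrow T$, we have $\psi(x,T)\to0$ as $x\to0$. By (3.4) this end has finite length. Finally, at time $T$ we have $\zeta=\psi$ and $G=w$, so $w\ge\eta\psi^{2\gamma}$. ∎

By [EMT] and the classification of rotationally symmetric shrinkers [K2], the singularity is modelled on $\mathbb R\times\Sigma$. We will not need this fact.

## 4. Flowing out of the singular end

Write $y^{-1}dy=\omega_1\mathbf i+\omega_2\mathbf j+\omega_3\mathbf k$ on $S^3$. Let $N_k$ be obtained from $[0,\infty)\times S^3/\mathbb Z_k$ by collapsing the circles $\{ye^{\mathbf i\vartheta}\}$ in the boundary. It is a plane bundle over $S^2$ with Euler number $\pm k$. We call its zero section the **core**. Consider metrics
$$ds^2+a^2\omega_1^2+b^2(\omega_2^2+\omega_3^2), \tag{4.1}$$
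where $s$ is the distance from the core. Such a metric is smooth when $a$ is odd with $a_s(0)=k$ and $b$ is even with $b(0)>0$.

These are the metrics invariant under left multiplication by $S^3$ and right multiplication by $e^{\mathbf i\vartheta}$ and $\mathbf j$. So Ricci flow preserves their form.

In parallel we treat $\mathbb R^4$, with $a=b$ and with the origin as core. We call this the **round case**. It is needed only for the orbifold continuation.

**Theorem 4.1.** *Let $k\ge3$ and let $f$ satisfy (3.1). Let $(N,\Sigma)$ be $(N_k,S^3/\mathbb Z_k)$ or $(\mathbb R^4,S^3)$. There are a complete Ricci flow $g(t)$, $t\in(0,1]$, of the form (4.1) on $N$, a compact set $Z\subset N$, and an equivariant identification $N\setminus Z=(0,\infty)\times\Sigma$, with the following properties.*

1. *On $N\setminus Z$ the flow extends smoothly to $t=0$, and $g(0)=dr^2+f^2g_\Sigma$ for $r\le r_1$. The set $Z$ is the core or a closed tubular neighbourhood of it.*
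2. *$|\mathrm{Rm}|\le C_\sigma t^{-\sigma}$ for every $\sigma>1$.*
3. *$a\le b$, $b_s\ge0$ and $R\ge1/(b^2+8t)$. Moreover $s\le D(b)$ for an increasing continuous function $D$, independent of $t$, with $D(0)=0$.*
4. *The slices are $\kappa$-noncollapsed at all scales, with $\kappa$ independent of $t$.*

As in [ACK], we smooth the tip at a small scale and prove estimates independent of that scale.

### 4.1 Equations

Set
$$u=b^2,\quad q=\frac{a^2}{b^2},\quad p=a_s,\quad\theta=\frac{bb_s}a,\quad A=\frac{a_s}a,\quad B=\frac{b_s}b.$$
The functions $u,q,p,\theta$ are smooth across the core. In the natural orthonormal frame, with $e_0=\partial_s$, the sectional curvatures are
$$K_{01}=-\frac{a_{ss}}a,\quad K_{02}=K_{03}=-\frac{b_{ss}}b,\quad K_{12}=K_{13}=\frac{q-p\theta}u,\quad K_{23}=\frac{4-3q-q\theta^2}u. \tag{4.2}$$
The other nonzero curvature components have four distinct indices and are constant multiples of $(p-q\theta)/u$; see [A2, §2].

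We have $u_s=2a\theta$, and the Ricci flow equations are
$$a_t=p_s+2pB-\frac{2aq}u,\qquad u_t=2a\theta_s+4p\theta+4q-8, \tag{4.3}$$
with $[\partial_t,\partial_s]=-(a_{ss}/a+2b_{ss}/b)\partial_s$. Define
$$\mathcal L=\partial_t-\partial_s^2-(2B-A)\partial_s,\qquad\mathcal P=\partial_t-\partial_s^2-(3A-2B)\partial_s.$$
From (4.3) and its $s$-derivative we get
$$\mathcal Lq=2Bq_s+\frac{8q(1-q)}u=\frac qu\big[4\theta(p-q\theta)+8(1-q)\big], \tag{4.4}$$
$$\mathcal Lp=\frac qu\big[8q\theta-(6+2\theta^2)p\big], \tag{4.5}$$
$$\mathcal P\theta=\frac2u(2p-q\theta)(1-\theta^2). \tag{4.6}$$
Since $q_s=2q(A-B)$, the product rule gives
$$\mathcal L(q\theta)=\frac qu\big[4p+8\theta-10q\theta-2q\theta^3\big].$$

Following Appleton [A2, §5], who found preserved inequalities of this type, put
$$U=p-2(1-q),\qquad V=p-q\theta+1-q.$$
Combining the equations above,
$$\frac uq\mathcal LU=-2(1-\theta)(3-\theta)U+8\big[2(1-q)+q(1-\theta)\big]\theta+4(1-q)(1-\theta^2), \tag{4.7}$$
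$$\frac uq\mathcal LV=-(2\theta^2+4\theta+10)V+2(1-q)(1-\theta)^2. \tag{4.8}$$

We will work with the scale-invariant inequalities
$$q\le1,\qquad0\le\theta\le1,\qquad p\le k+1,\qquad U\ge0,\qquad V\ge0. \tag{4.9}$$
Where $a=b$, they reduce to $0\le b_s\le1$.

### 4.2 Approximating metrics

We can make $f$ affine beyond any chosen point by multiplying $f''$ by a cutoff on a very short adjacent interval. On that interval $f$ and $f'$ change arbitrarily little. So the strict inequalities $0<f'<1/(10k)$ and $ff''<1/2$ persist.

Use this first to extend $f$ to $(0,\infty)$, affine for large $r$. Then, for small $\delta>0$, do the same just to the left of $r=\delta$, and continue the affine function down to its zero. The tip becomes an exact cone of slope $\varepsilon\in[f'(\delta)/2,1/(10k))$. Throughout, $uR=6(1-f'^2-ff'')\ge2$. We now cap this cone.

*On $N_k$.* Put $s_0=4/(3k)$. Choose a smooth concave function $\beta$ with $\beta=ks$ near $0$ and $\beta=1$ for $s\ge s_0$. Let
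$$b=1+\varepsilon\int_0^s\beta,\qquad a=\beta b.$$
This metric is smooth, and it is the cone of slope $\varepsilon$ for $s\ge s_0$. It has
$$q=\beta^2,\qquad\theta=\varepsilon,\qquad p=b\beta'+\varepsilon q\le k+1,\qquad V=b\beta'+1-q\ge0 .$$
For $s<s_0$, concavity gives $\beta\le ks$ and $1-\beta\le\beta'\cdot(s_0-s)$. Thus
$$2(1-q)\le2(1+ks)(s_0-s)\beta'\le\frac{49}{18k}\beta'\le p,$$
so $U\ge0$. Finally, (4.2) gives
$$uR=-2u\frac{\beta''}\beta-10\varepsilon b\beta'+8-2q-4p\varepsilon-2q\varepsilon^2\ge6-14(k+1)\varepsilon-2\varepsilon^2\ge2.$$

*In the round case.* Take $b$ concave, equal to $\sin s$ near $0$ and affine of slope $\varepsilon$ for large $s$. Then $R>0$ everywhere, and $uR\ge2$ outside a compact set.

In either case, scale the cap down sufficiently and substitute it for the conical tip. We obtain complete metrics $g_\delta$ on $N$ of bounded curvature, equal to $dr^2+f^2g_\Sigma$ for $r\ge\delta$. They satisfy (4.9), $\inf\theta>0$, and
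$$R\ge\frac1{u+\delta},\qquad\theta\ge\eta_\gamma\min(1,u^\gamma)\quad(0<\gamma<\tfrac12), \tag{4.10}$$
with $\eta_\gamma>0$ independent of $\delta$. For the last bound, note that $\theta\ge f'(\delta)/2$ and $u\le f(\delta)^2$ in the modified region near the tip.

Let $g_\delta(t)$, $t\in[0,T_\delta)$, be the maximal bounded-curvature Ricci flow from $g_\delta$. We consider only times $t\le1$.

### 4.3 Preserved inequalities

**Lemma 4.2.** *Along $g_\delta(t)$, the inequalities (4.9) hold, $\theta\ge\inf\theta(\cdot,0)$, and $R\ge1/(u+8t+\delta)$.*

*Proof.* Work on a compact time interval. There the curvature is bounded, the metrics are uniformly equivalent, and $u$ is proper. In this proof constants may depend on $\delta$ and on the interval.

On $N_k$, the functions $q$ and $1/u$ are bounded. By (4.2), so are $B^2=q\theta^2/u$ and $AB=p\theta/u$. Outside a compact set, $1/q$ is bounded, and so is $A$, by comparison in the Riccati equation $A_s+A^2=-K_{01}$. Thus $|p|+|\theta|\le Cb$. In the round case, $p^2=\theta^2=1-uK_{23}$. In both cases,
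$$|u_t|+|u_{ss}|+|Au_s|+|Bu_s|\le C(1+u).$$

This yields the following maximum principle. Suppose finitely many invariant functions $F_i=O(1+b)$ satisfy, off the core,
$$\partial_tF_i\ge\partial_s^2F_i+(m_iA+n_iB)\partial_sF_i+\sum_jc_{ij}F_j.$$
Here $m_i,n_i$ are constants, the $c_{ij}$ are bounded above, and $c_{ij}\ge0$ for $i\ne j$. If all $F_i\ge0$ initially and on the core, then all $F_i\ge0$.

To prove it, add $\epsilon e^{C't}(1+u)$ to each $F_i$, with $C'$ large, and consider a first zero. For the functions $\mathrm{const}\pm\theta$ on $N_k$, no hypothesis on the core is needed. Their equations extend to the core, where $3A\partial_sF=3\partial_s^2F$ is nonnegative at a minimum.

On $N_k$ we have $q=0$ and $p=k$ on the core. Apply the principle in the following order.

1. Equation (4.4) gives $1-q\ge0$.
2. Equation (4.6), read as a linear equation for $1\pm\theta$, gives $|\theta|\le1$.
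3. Equation (4.5) gives $k+1-p\ge0$, because $8q\theta\le6(k+1)$.
4. Equation (4.8) gives $V\ge0$.
5. Equation (4.6) implies $\mathcal P\theta\ge\frac2u(1-\theta^2)(2U-q\theta)$. Together with (4.7), this is a system of the required form for $(U,\theta)$. So $U,\theta\ge0$.

In the round case $\theta=1$ on the core. The equation $\mathcal P\theta=2K_{23}\theta$ gives $\theta\ge0$. Then $\mathcal P(1-\theta)=-\frac2u\theta(1+\theta)(1-\theta)$ gives $\theta\le1$. This proves (4.9).

Now observe that
$$2p-q\theta=\tfrac34U+\tfrac54V+\tfrac14(q\theta+1-q)\ge\tfrac14\theta.$$
Hence
$$\mathcal P\theta\ge\frac{\theta(1-\theta)}{2u}\ge0, \tag{4.11}$$
which gives the lower bound for $\theta$.

Finally, (4.3) gives $(\partial_t-\Delta)(u+8t)=4q(1-\theta^2)\ge0$. So $1/(u+8t+\delta)$ is a bounded subsolution of the heat equation, while $R$ is a bounded supersolution. The bound for $R$ follows from (4.10). ∎

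### 4.4 The cap opens immediately

This is the main estimate. Fix $\alpha=1/(200k)$ and $\gamma\in(0,\alpha)$. Put $\sigma=1+\gamma/\alpha$, which can be any number in $(1,2)$. Define
$$\phi=\eta_\gamma\,u^{-\alpha}(u+t)^{\alpha+\gamma}(1+u)^{-2\gamma},\qquad\Theta(u,t)=\frac\phi{1+\phi}.$$
Note that
$$\phi\ge\tfrac14\eta_\gamma(t^\sigma/u)^\alpha\qquad\text{when }u\le1. \tag{4.12}$$

**Lemma 4.3.** *We have $\theta>\Theta$ wherever $u>0$. On $N_k$ we have $u\ge ct^\sigma$, with $c>0$ independent of $\delta$.*

*Proof.* By (4.3) and (4.9),
$$\mathcal Pu=-8+4q+4q\theta^2-4p\theta\in[-4k-12,0],\qquad u_s^2\le4u.$$
Hence each $v\in\{u,\,u+t,\,1+u\}$ satisfies $|\mathcal P\log v|\le10k/u$ and $|\partial_s\log v|\le2/\sqrt u$. The absolute values of the exponents in $\phi$ sum to at most $5\alpha$. So $\ell=\log\phi$ satisfies
$$|\mathcal P\ell|+\ell_s^2\le\frac{50k\alpha+100\alpha^2}u<\frac1{2u}.$$
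Consequently
$$\mathcal P\Theta=\Theta(1-\Theta)\big[\mathcal P\ell-(1-2\Theta)\ell_s^2\big]<\frac{\Theta(1-\Theta)}{2u}. \tag{4.13}$$

Initially $\theta>\Theta$, by (4.10). The same holds near infinity, since $\Theta\to0$ there while $\theta$ has a positive lower bound. In the round case it also holds near the origin, where $1-\theta=O(u)$ and $1-\Theta\ge c'u^\alpha$ on compact time intervals.

If the inequality failed, there would therefore be a first point of equality. There $\mathcal P(\theta-\Theta)\le0$, even if the point lies on the core of $N_k$. This contradicts (4.11) and (4.13).

On $N_k$, the function $u$ is smallest on the core. There (4.3) reads
$$u_t=4(k\theta-2).$$
By (4.12), we can choose $c\in(0,1/2)$ such that $u\le ct^\sigma$ implies $\phi\ge3$, and hence $\theta>3/4$. Since $k\ge3$, at a first time when $u=ct^\sigma$ on the core we would have
$$u_t>1\ge(ct^\sigma)'.$$
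This is impossible. ∎

### 4.5 Lengths and volumes

Where $q\le1/2$, we have $a_s\ge2(1-q)\ge1$ and
$$(a/b)_s=\frac{p-q\theta}b\ge\frac{2-3q}b>0 .$$
So this region is an initial interval in $s$, on which $s\le a\le b$. It is empty in the round case. Beyond it, $b_s=\sqrt q\,\theta\ge\Theta(b^2,0)/\sqrt2$. Therefore
$$a\ge\min(s,b/\sqrt2),\qquad s\le D(b):=b+\sqrt2\int_0^b\frac{d\xi}{\Theta(\xi^2,0)}. \tag{4.14}$$
The integral converges because $2\gamma<1$.

Next we show that
$$\operatorname{vol}B(y,r)\ge\kappa r^4\qquad\text{for }r\le b(y), \tag{4.15}$$
with $\kappa=\kappa(k)>0$. Each cross-section has nonnegative curvature, since $a\le b$. It fibres over a round sphere of radius $b/2$, with fibres of length between $2\pi a/k$ and $2\pi a$. An intrinsic ball of radius $5a$ contains the preimage of a disc of radius $a$, so it has volume at least $ca^3$.

For $s\in[s(y)+r/4,s(y)+r/2]$, (4.14) gives $a\ge r/4$. By Bishop–Gromov, intrinsic balls of radius $r/2$ in these cross-sections have volume at least $c'r^3$. Integrating in $s$ proves (4.15).

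Now suppose $|\mathrm{Rm}|\le r^{-2}$ on $B(y,r)$. Follow the outward radial segment of length $r/2$ from $y$. If $b\le r/4$ along it, then $1-b_s^2\le uK_{23}\le1/16$. This forces $b$ to increase by more than $r/4$, a contradiction. So $b>r/4$ at the endpoint. Applying (4.15) there proves uniform noncollapsing at all scales.

### 4.6 Curvature

**Lemma 4.4.** *We have $|\mathrm{Rm}|\le C_\sigma t^{-\sigma}$ with $C_\sigma$ independent of $\delta$. In particular $T_\delta>1$.*

*Proof.* We use a blow-up argument similar to [A2, §7]. If the bound fails, choose almost-maximum points of $t^\sigma|\mathrm{Rm}|$ on compact time intervals. This gives $\delta_j,y_j,t_j$ such that $\mu_j=|\mathrm{Rm}|(y_j,t_j)$ satisfies
$$\mu_jt_j^\sigma\to\infty,\qquad|\mathrm{Rm}|\le8\mu_j\ \text{ on }N\times[t_j/2,t_j].$$
Rescale by $\mu_j$. The rescaled time intervals exhaust $(-\infty,0]$, and Shi's estimates bound all derivatives of curvature.

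Along any sequence of points where the rescaled $b$ tends to infinity, every curvature component except possibly $K_{01}$ tends to zero. For the components other than $K_{02}=K_{03}$, this follows from (4.2) and (4.9). For $K_{02}=-B_s-B^2$, use $0\le B\le1/b$. The average of $K_{02}$ over any outward interval of fixed length tends to zero, and $\partial_sK_{02}$ is bounded. So $K_{02}\to0$.

On $N_k$, Lemma 4.3 shows that the rescaled $b$ tends to infinity uniformly. By (4.15) and Hamilton's compactness theorem, a subsequence converges to a complete nonflat ancient flow of bounded curvature. In this limit all balls satisfy $\operatorname{vol}B(y,r)\ge\kappa r^4$. Since $K_{01}=R/2+o(1)$ and $R>0$, the limit has nonnegative curvature operator. This contradicts (P2).

In the round case $K_{01}=K_{02}$, so the rescaled $b(y_j)$ must stay bounded. By (4.12) and Lemma 4.3, $b_s=\theta\to1$ uniformly wherever the rescaled $b$ is bounded. The pointed limit at the final time is therefore Euclidean. This contradicts $|\mathrm{Rm}|=1$ at the base point. ∎

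### 4.7 Proof of Theorem 4.1

On each compact subset of $(0,\infty)\times\Sigma$, the metric $g_\delta(0)$ is independent of $\delta$ for small $\delta$. By (P1) for small times and Lemma 4.4 for later times, the curvature there is uniformly bounded on $[0,1]$. By Shi's local estimates, a subsequence converges smoothly on $(0,\infty)\times\Sigma\times[0,1]$. In particular, $b_\delta(r,1)$ is bounded for each fixed $r$. By monotonicity, so is its value on the core.

To take a limit on all of $N$, use as radial coordinate the distance $\rho$ from the core at time $1$. At that time, extend $a_\delta$ and $b_\delta$ to odd and even functions of $\rho\in\mathbb R$. They solve $a''=-K_{01}a$ and $b''=-K_{02}b$. The initial values and all derivatives of the coefficients are uniformly bounded. By Lemma 4.3 and (4.14), a subsequence converges smoothly to a complete metric on $N$. The curvature bounds then give smooth subconvergence on $N\times(0,1]$.

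Let $\rho_\delta(r)$ be the change between the two radial coordinates. It is locally bounded by (4.14). Its derivative $|\partial_r|_{g_\delta(1)}$ converges smoothly to a positive function. So a subsequence converges to a diffeomorphism from $(0,\infty)$ onto an interval $(\rho_*,\rho^*)$ with $\rho_*\ge0$. Here $\rho^*=\infty$, because (P1) applies uniformly on $\{r\ge1\}$.

This diffeomorphism identifies the two limits. Put $Z=\{\rho\le\rho_*\}$. Property 1 follows, and properties 2–4 pass to the limit from §§4.3–4.6. ∎

## 5. Constructing the continuations

Let $g(t)$ be the flow of Proposition 3.1. In this section we measure time from $T$.

### 5.1 The caps

For $\Sigma=S^3/\mathbb Z_k$ or $\Sigma=S^3$, Theorem 4.1 gives a flow out of the end $x\downarrow0$ of $(\Omega,g(T))$.

For $\Sigma=S^3/Q_8$, take $k=4$. Right multiplication by $\mathbf j$ is an isometric involution of $N_4$. It acts freely on the cross-sections and antipodally on the core. So the flow descends to a smooth plane bundle over $\mathbb{RP}^2$ with cross-section $S^3/Q_8$. Conclusions 1–4 of Theorem 4.1 persist. We call this the $\mathbf i$-cap.

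Conjugation by $\varpi=(1+\mathbf i+\mathbf j+\mathbf k)/2$ permutes $\mathbf i,\mathbf j,\mathbf k$ cyclically. Thus
$$J(yQ_8)=y\varpi Q_8$$
is an isometry of $S^3/Q_8$ of order three. Changing the identification of the cross-section by powers of $J$ produces a $\mathbf j$-cap and a $\mathbf k$-cap. All three have the same initial metric.

### 5.2 Gluing

Choose a cap for each end of $\Omega$, using the reflection $x\mapsto2\pi-x$ for the second. This gives a closed manifold
$$M_+=Z_{\rm left}\cup\Omega\cup Z_{\rm right}.$$
Let $g^{\rm cap}(t)$ denote the two cap flows. Let $g^{\rm mid}(t)$ be the Ricci flow of a smooth warped product metric on $S^1\times\Sigma$ that agrees with $g(T)$ for $x\in[\frac14,2\pi-\frac14]$.

Choose a cutoff $\chi(x)$ equal to $1$ on $[1,2\pi-1]$ and supported in $[\frac12,2\pi-\frac12]$. Put
$$\bar g=\chi g^{\rm mid}+(1-\chi)g^{\rm cap}.$$
Outside the two transition regions, $\bar g$ is a Ricci flow. Inside them it is smooth up to $t=0$, and its error is negligible by Lemma 2.2. Theorem 4.1(2) and Shi's estimates give the curvature hypothesis of Theorem 2.1.

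We obtain a Ricci flow $g_+$ on $M_+$ with $g_+-\bar g$ negligible. This proves (C1). Together with the Type I bound, it also proves (A4).

### 5.3 The remaining conditions

For small $x_0$, consider $C(x_0)=Z_{\rm left}\cup\{0<x\le x_0\}$, and likewise its counterpart on the right. Let $b_0=b(x_0,t)$. By Theorem 4.1(3), for small $t$,
$$\operatorname{diam}C(x_0)\le C\big(D(b_0)+b_0\big),\qquad\operatorname{vol}C(x_0)\le Cb_0^3D(b_0),\qquad\inf_{C(x_0)}R\ge\frac1{b_0^2+8t}-o(1).$$
As $t\downarrow0$ we have $b_0\to\psi(x_0,T)$, and this tends to zero with $x_0$.

The diameter bound and (C1) give (C2). The volume bound gives (A2), using (3.4) for times before the singularity.

The scalar curvature bound, together with $R\ge5/\psi^2$ before the singularity, shows that $R$ is proper and bounded below on $\mathcal M$. Its spatial minimum is therefore continuous at the singular time. It is nondecreasing on both sides by the maximum principle. This proves (A1).

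Before the singularity, (A3) is Perelman's noncollapsing theorem [P, §4]. Afterwards, every $\bar g$-ball of sufficiently small radius lies either in a region where $\bar g$ is a cap flow or in a fixed compact subset of $\Omega$. So (A3) follows from Theorem 4.1(4), since the metrics and curvatures of $g_+$ and $\bar g$ differ negligibly.

### 5.4 Topology

*Proof of Theorem A(1).* Two $\mathbf i$-caps give the double of a disc bundle over $\mathbb{RP}^2$. This is an $S^2$-bundle $Y$ over $\mathbb{RP}^2$, and $\pi_1(Y)=\mathbb Z_2$.

An $\mathbf i$-cap and a $\mathbf j$-cap give, by van Kampen's theorem, a manifold with fundamental group $Q_8/\langle\mathbf i,\mathbf j\rangle=1$. The group $S^3$ acts on it with cohomogeneity one and principal isotropy $Q_8$. The singular isotropy groups are the normalizers of the circles $e^{\mathbf i\vartheta}$ and $e^{\mathbf j\vartheta}$. This is the group diagram of the conjugation action on the unit sphere of traceless symmetric real $3\times3$ matrices. So the manifold is diffeomorphic to $S^4$. ∎

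*Proof of Theorem B.* Two $N_k$-caps give the double of a disc bundle over $S^2$, which is an $S^2$-bundle over $S^2$.

For the other continuation, lift the flow to $S^1\times S^3$ and use two round caps. This gives an admissible continuation on $S^4$. It is $\mathbb Z_k$-invariant by Theorem 2.1, and its quotient is the required orbifold flow. ∎

*Proof of Corollary C.* Lift the flow of Theorem A to the $m$-fold cover of the circle factor. Then $\Omega$ has $m$ components. For any $0\le l\le m$, continue $l$ of them on $S^4$ and the others on $Y$. Take the product with a fixed flat torus $T^{n-4}$. Admissibility is preserved. The resulting manifolds are distinguished by the number of components whose fundamental group has torsion. ∎

## 6. Every smooth continuation breaks symmetry

*Proof of Theorem A(2).* Suppose the assertion fails for $(M_+,g_+,\iota)$. Then every isometry $\Phi$ of $g_0$ extends to an isometry $\Phi_+$ of all the metrics $g_+(t)$, with $\Phi_+\circ\iota=\iota\circ\Phi$.

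By (C2), $M_+$ is connected. An isometry of a connected manifold is determined, continuously, by its 1-jet at a point. So $\Phi\mapsto\Phi_+$ is a continuous homomorphism. Hence the left action of $S^3$ extends to a smooth isometric action on $M_+$ with principal orbits $S^3/Q_8$. The isometry $J$ extends to an isometry $J_+$ commuting with this action.

By the structure theorem for cohomogeneity-one actions [Mo], the orbit space is a circle or a compact interval. It cannot be a circle. Otherwise take $K=[x_0,2\pi-x_0]\times\Sigma$ with $x_0<1$ and $\iota(K)$ $\varepsilon$-dense. The complementary arc of the orbit space has length at most $2\varepsilon$, so the two boundary orbits of $\iota(K)$ are at distance at most $2\varepsilon$. For small $\varepsilon$, this contradicts the convergence of distances in (C2).

Fix a time, and let $c$ be the geodesic through $\iota(\pi,Q_8)$ normal to the orbits. It reaches an end orbit at a point with isotropy group $H\supset Q_8$, where $H/Q_8$ is a sphere.

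Consider the isometry $I(y)=\varpi^{-1}\cdot J_+(y)$. It fixes the curve $x\mapsto\iota(x,Q_8)$ and preserves each orbit in $\iota(\Omega)$. So it fixes $c$ pointwise. Since
$$I(h\cdot y)=(\varpi^{-1}h\varpi)\cdot I(y),$$
the element $\varpi$ normalizes $H$. There are three cases.

- If $\dim H=3$, then $H/Q_8=S^3/Q_8$, which is not a sphere.
- If $\dim H=1$, its Lie algebra is a line invariant under conjugation by $Q_8$. It is therefore one of the three coordinate axes. None of these is invariant under $\varpi$.
- If $\dim H=0$, then $Q_8$ has index two in $H$. So $H/Q_8$ is a subgroup of order two in $N_{S^3}(Q_8)/Q_8$, the symmetric group on three letters. No such subgroup is normalized by an element of order three.

Each case is impossible. ∎
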